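\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\slt}{\mathfrak{sl}(2)}
\newcommand{\T}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\z}{\mathsf z}
\newcommand{\qd}{\mathsf d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lob}{\operatorname{Lob}}
\newcommand{\brk}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
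\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Holonomy invariants and ideal triangulations]{Holonomy invariants of links and state sums of ideal triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blanchet, Geer, Patureau-Mirand and Reshetikhin used the $r$-dimensional cyclic modules of quantum $\slt$ to define an invariant of links with a flat $\SL_2(\C)$ connection. We prove that, up to a root of unity, this invariant is $r^{3/2}$ times the quantum dilogarithm state sum of any ideal triangulation of the exterior which carries the connection. At the complete hyperbolic structure of a knot, this sum is the normalized level $r$ one-loop invariant of Dimofte and Garoufalidis. We deduce that the ADO and Kashaev invariants of every knot are state sums of an ideal triangulation of a satellite. We also prove the volume conjecture for the holonomy invariants of links whose exteriors are built from regular ideal tetrahedra or octahedra.
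\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two constructions attach a number to a link $L\subset S^3$, a flat $\SL_2(\C)$ connection on its exterior and a root of unity. The first starts from a diagram. Kashaev and Reshetikhin \cite{KR} found a holonomy braiding on the cyclic modules of the unrestricted quantum group, and Blanchet, Geer, Patureau-Mirand and Reshetikhin \cite{BGPR} turned it into a link invariant $F'$. For reducible connections $F'$ is a normalization of the ADO invariant \cite{ADO}, which contains Kashaev's invariant \cite{K1,MM}. Much less is known for irreducible connections, except at a fourth root of unity, where $F'$ refines the Reidemeister torsion \cite{MS1}.

The second construction starts from a triangulation and puts a cyclic quantum dilogarithm in each tetrahedron. It goes back to Kashaev and was developed by Baseilhac and Benedetti \cite{BB1,BB2}. Dimofte and Garoufalidis \cite{DG} derived a sum of this kind from Chern--Simons theory with gauge group $\SL_2(\C)$. Their sum is the conjectural constant term in the quantum modularity of Kashaev's invariant, see also \cite{GZ}. For fibered manifolds, Garoufalidis and Yu \cite{GY1,GY2} have compared such sums with the traces of the intertwiners of Bonahon and Liu \cite{BL}.

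The two constructions are expected to agree. A relation of $F'$ with analytically continued Chern--Simons theory is suggested in \cite{BGPR}, and its equivalence with quantum hyperbolic state sums is anticipated in \cite[Section 1.6]{MS2}. For the trivial connection there is such a comparison in \cite{BB3}. The local evidence is also strong: the $R$-matrix is a product of four flips \cite{K2,HI,SS}, and the holonomy braiding is a product of four cyclic dilogarithms \cite{MR}. However, the resulting octahedral decomposition is not an ideal triangulation of the link exterior, because it has two extra vertices. Moreover, $F'$ requires cutting a strand and multiplying by a modified dimension, and neither operation is visible in an ideal triangulation.

Our main result, Theorem \ref{T:main}, identifies the two constructions. Let $r$ be the dimension of the cyclic modules, and let $\T$ be an ideal triangulation of the exterior on which the connection is given by a solution of the gluing equations. We define a state sum $S(\T)$ which extends that of \cite{DG} to all such solutions, and we prove that
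$$F'(L)=r^{3/2}\,S(\T)\qquad\text{up to a root of unity.}$$
This holds for every link, every $r\ge2$ and every connection whose meridians have trace different from $\pm2$. A suitable $\T$ exists whenever the holonomy is Zariski dense. The right hand side is also defined at the complete hyperbolic structure.

We give two applications. Ideal triangulations are usually said to miss the abelian connections. Corollary \ref{C:abelian} shows that the ADO and Kashaev invariants of every knot are nevertheless computed by $S$, after a connected sum with one fixed link. Theorem \ref{T:volume} proves that $|F'|$ grows at the rate of the hyperbolic volume when the exterior is built from regular ideal tetrahedra or octahedra, for every connection carried by the corresponding triangulation. Every link is a sublink of such a link. This behavior was conjectured by McPhail-Snyder \cite{MS2} for boundary parabolic connections, and the corresponding problem for the quantum hyperbolic invariants of the figure-eight knot is treated in \cite{BBA}. We do not prove the volume conjecture for general links. We also do not determine the root of unity in the formula, or translate it into the normalization of \cite{BB2}.

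The proof does not remove the two extra vertices. We place them on the cusps of a second link. In this way a braid for $L'$ can be inserted into a triangulation for $L$, which gives an ideal triangulation for the connected sum $L\#L'$. We show that the insertion multiplies the state sum by the invariant of $L'$ cut open. Exchanging the two links gives another triangulation of the same manifold, so one explicit link determines the ratio of the two invariants. The exchange relies on the connectivity theorem of Kalelkar, Schleimer and Segerman \cite{KSS}.

Section \ref{S:hol} recalls the invariant $F'$. Section \ref{S:sum} defines the state sum and Section \ref{S:layer} proves its invariance. In Section \ref{S:braid} we express holonomy braidings by flips. The main theorem is proved in Section \ref{S:main}, and Section \ref{S:volume} is devoted to volumes. Three proofs are postponed to the Appendices.

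\section{Holonomy invariants}\label{S:hol}

Here we recall what we need from \cite[Section 6]{BGPR}. Fix $\ell\ge3$ and $\xi=e^{2\pi i/\ell}$, and let $r$ be the order of $q=\xi^2$. Put
$$s=(-1)^\ell\xi,\qquad \eta=-s,\qquad \delta=\frac{r-1}{2r},\qquad \{1\}=\xi-\xi^{-1}.$$
Thus $s^2=\eta^2=q$ and $s^r=-1$. The symbol $\doteq$ denotes equality up to a root of unity.

\subsection{Basic definitions}
The algebra $U$ has generators $E,F,K^{\pm1}$ with $KE=qEK$, $KF=q^{-1}FK$ and $[E,F]=(K-K^{-1})/\{1\}$. Its coproduct is
$$\Delta E=1\otimes E+E\otimes K,\qquad \Delta F=K^{-1}\otimes F+F\otimes1,\qquad \Delta K=K\otimes K.$$
Its center is generated by $\Omega=\{1\}^2EF+\xi^{-1}K+\xi K^{-1}$ and by
$$\kappa^{\pm1}=K^{\pm r},\qquad \varepsilon=\{1\}^rE^r,\qquad \varphi=(-1)^\ell\{1\}^rK^rF^r.$$
A coloring of a diagram by central characters describes a flat connection \cite[Appendix B]{BGPR}. A path crossing an upward strand from left to right has holonomy
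$$\varphi_+=\begin{pmatrix}\kappa&0\\ \varphi&1\end{pmatrix}\qquad\text{or}\qquad \varphi_-=\begin{pmatrix}1&\varepsilon\\0&\kappa\end{pmatrix}$$
according as it passes in front of the strand or behind it. The meridian has holonomy $\varphi_+\varphi_-^{-1}$.

\begin{definition}
A \emph{colored link} is an oriented link $L\subset S^3$ with exterior $M$, together with a representation $\rho:\pi_1(M)\to\SL_2(\C)$ and, for each component $L_i$,
\begin{enumerate}
\item a line fixed by its peripheral subgroup, on which the meridian $\mu_i$ has eigenvalue $\lambda_i$;
\item a number $x_i$ with $x_i^r=(-1)^{\ell+1}\lambda_i$.
\end{enumerate}
We require that either $\lambda_i\ne\pm1$, or $\rho(\mu_i)=(-1)^{r-1}\Id$ and $x_i=(-1)^{\ell-1}$. In the second case $L_i$ is called \emph{central}.
\end{definition}

The lines give an equivariant map from the boundary components of the universal cover of $M$ to $\mathbb P^1(\C)$. Its values are called \emph{flags}. A strand of $L_i$ carries the simple module with its central character and with $\Omega=x_i+x_i^{-1}$. This module has dimension $r$. For a central component it is the Steinberg module.

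The holonomy braiding of a positive crossing implements $\tau\circ\RR$. Here $\tau$ is the flip of tensor factors, and $\RR$ is the specialization of conjugation by the universal $R$-matrix. It satisfies
\begin{equation}\label{E:R}
\RR\circ\Delta=\tau\circ\Delta,\qquad \RR(E\otimes1)=E\otimes K,\qquad \RR(1\otimes F)=K^{-1}\otimes F.
\end{equation}
Write $L$ as the closure of an $n$-braid $\beta$ whose first strand lies on $L_1$, and choose a gauge in which the coloring exists. The product of the braidings is an endomorphism $C_\beta$ of $V_1\otimes\cdots\otimes V_n$, and the normalization of \cite{BGPR} gives $\det C_\beta\doteq1$. By Schur's lemma, this and the intertwining property determine $C_\beta$ up to a root of unity. Define $\brk L$ and $F'(L)$ by
\begin{equation}\label{E:F}
\brk L\Id_{V_1}=\tr_{2,\dots,n}\big((1\otimes K^{1-r}\otimes\cdots\otimes K^{1-r})\,C_\beta\big),\qquad F'(L)=\qd(x_1)\brk L.
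\end{equation}
The modified dimension is $\qd(x)\doteq r(x-x^{-1})/(x^r-x^{-r})$, with $\qd(\pm1)\doteq1$. It is proved in \cite{BGPR} that $F'(L)$ is an invariant of the framed colored link, up to a root of unity. It depends neither on the gauge nor on the component which is cut.

\subsection{Example: the keychain}\label{SS:key}
Let $\KK$ be the link formed by an unknot, its \emph{core}, and three parallel meridians, its \emph{rings}. It is the closure of $\sigma_1^2\sigma_2\sigma_3^2\sigma_2$, with the core as second strand. We take the core to be central. The meridians $g_1,g_2,g_3$ of the rings can then be arbitrary matrices with trace different from $\pm2$.

By \cite[Section 6.4]{BGPR}, a ring of any color acts on the Steinberg module by $r$, up to a root of unity. Cutting the core, we get
\begin{equation}\label{E:keyF}
F'(\KK)\doteq r^3.
\end{equation}

\section{State sums of ideal triangulations}\label{S:sum}

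In this section we define the state sum without choosing coordinates. The definition is a root of unity version of Dimofte's symplectic gluing \cite{D}.

\subsection{Quantum tori}
Let $\Lambda$ be a lattice with an integral skew form $\omega$. Its \emph{quantum torus} has a basis $W(v)$, $v\in\Lambda$, with
$$W(v)W(v')=\eta^{\omega(v,v')}W(v+v').$$
The element $W(v)^r=W(rv)$ is central and multiplicative in $v$. On an irreducible module it acts by a scalar $[v]$. Up to roots of unity, $[v]$ makes sense for all $v\in\Lambda\otimes\Q$.

Our modules are spaces of functions on $(\Z/r)^n$ with the usual Hermitian norm. Each $W(v)$ acts by a \emph{monomial}, that is, by a scalar times a product of clock and shift matrices.

A nonzero vector, covector or matrix is \emph{Gaussian} if it is supported on a coset of a subgroup, and equals there a positive constant times a polynomial map of degree at most two with values in the roots of unity. We use the following standard consequences of the evaluation of quadratic Gauss sums, compare \cite{HDD}.
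\begin{enumerate}
\item Tensor products and nonzero contractions of Gaussian tensors are Gaussian. The projector onto a joint eigenspace of commuting monomials is Gaussian.
\item A one-dimensional joint eigenspace therefore contains a unit Gaussian vector, which is unique up to a root of unity.
\item An isomorphism between irreducible modules is a multiple of a unitary Gaussian matrix. A power of this matrix is scalar, so its determinant is a root of unity.
\end{enumerate}

\subsection{The vector of a tetrahedron}
Consider an oriented ideal tetrahedron with shapes $z$, $z'=1/(1-z)$ and $z''=1-1/z$, in counterclockwise order as seen from a cusp. Its lattice has a basis $\z,\z',\z''$ with
$$\omega(\z,\z')=\omega(\z',\z'')=\omega(\z'',\z)=1.$$
Put $t=\z+\z'+\z''$, and write $Z,Z',Z''$ for the generators of the quantum torus. Choose roots $\theta^r=z$ and $(\theta'')^r=z''$. Let $\VV$ be the module of functions on $\Z/r$ with
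$$(Zw)(m)=\theta q^{-m}w(m),\qquad (Z''w)(m)=\theta''w(m-1),\qquad W(t)=s.$$
Then $[\z]=z$, $[\z']=z'$ and $[\z'']=z''$. The equation
\begin{equation}\label{E:psi}
(Z''+Z^{-1}-1)\psi=0
\end{equation}
has a line of solutions, given by $\psi(m)=\psi(0)(\theta'')^m/(q\theta^{-1};q)_m$. Since $ZZ''=-(Z')^{-1}$, Equation \eqref{E:psi} is equivalent to its cyclic permutations.

Let $\psi^{\z}$ be a solution such that the product of its coordinates in a basis of unit Gaussian eigenvectors of $Z$ is a root of unity. Define $\psi^{\z'}$ and $\psi^{\z''}$ in the same way. The next lemma is a form of the Fourier symmetry of the cyclic dilogarithm \cite{KMS}. It is proved in Appendix \ref{A:sym}.

\begin{lemma}\label{L:sym}
We have $\psi^{\z''}\doteq(z')^{-\delta}\psi^{\z}$, and similarly after a cyclic permutation.
\end{lemma}

Let $f_{\z}$ be the linear form with values $1,0,0$ on $\z,\z',\z''$. We call it \emph{taut}. Any rational linear form with $f(t)=1$ can be written $f=f_{\z}+\omega(u,\cdot)$, and we put $\psi^f=[u]^{-\delta}\psi^{\z}$. Since $f_{\z''}=f_{\z}+\omega(\z',\cdot)$, Lemma \ref{L:sym} shows that $\psi^f$ does not depend on which edges are called $\z$. By construction,
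\begin{equation}\label{E:flat}
\psi^{f+\omega(u,\cdot)}\doteq[u]^{-\delta}\psi^f.
\end{equation}

\subsection{The state sum}
Let $P$ be a collection of tetrahedra with some faces glued. Let $\Lambda_P$ be the sum of their lattices, with all the elements $t$ identified, and let $\VV_P$ be the tensor product of their modules. For an edge $e$, let $v_e\in\Lambda_P$ be the sum of the generators at its corners. For a normal path $\gamma$ in a vertex link, let $h(\gamma)$ be the usual signed sum of the corners around which $\gamma$ turns. The sign is chosen so that, for a peripheral curve, $[h(\gamma)]$ is the derivative of $\rho(\gamma)$ at the flag. In particular $[h(\mu_i)]=\lambda_i^{-2}$.

For two sides of a triangle $F$, put $\epsilon_F(e,e')=1$ if $e'$ follows $e$ clockwise, and extend $\epsilon_F$ to a skew form. Inside one tetrahedron, the pairings below are sums of contributions of faces, and the contributions of two glued faces cancel. This is the computation of Neumann and Zagier \cite{NZ}, and it gives:
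\begin{enumerate}
\item[(P1)] $\omega(v_e,v_{e'})=\sum_F\epsilon_F(e,e')$, where $F$ runs over the unglued faces, seen from outside.
\item[(P2)] $\omega(v_e,h(\gamma))$ is a sum over the endpoints of $\gamma$, which we take on unglued faces. Up to a common sign, an endpoint at a corner of $F$ contributes $1$ for each of the two sides of $F$ at this corner, and $-1$ for the third side.
\end{enumerate}

Now let $\T$ be an ideal triangulation of the exterior $M$ of a colored link. We call $\T$ \emph{nondegenerate} if the two ends of each lifted edge have different flags. The cross ratios of the flags then solve the gluing equations. A \emph{flattening} is a linear form $f:\Lambda_\T\to\Q$ such that $f(t)=1$, $f(v_e)=2$ for all edges, and $f(h(\gamma))=0$ for all meridians and longitudes.

\begin{lemma}[Neumann]\label{L:N}
Flattenings exist, and any two differ by $\omega(u,\cdot)$ with $u$ a rational combination of the $v_e$. The vectors $v_e$ and $h(\mu_i)$ span a primitive Lagrangian sublattice of $\Lambda_\T/\Z t$.
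\end{lemma}

\begin{proof}
The first assertion is proved in \cite{N}. Let $I$ be the span of the $v_e$ in $\Lambda_\T/\Z t$. The end compactification of $M$ is simply connected, since meridians generate $\pi_1(M)$. Hence \cite[Section 4]{N} identifies $I^\perp/I$ with the kernel of $H_1(\partial M;\Z)\to H_1(M;\Z/2)$, in such a way that $h(\gamma)$ corresponds to $2\gamma$. The meridians form a basis of $H_1(M;\Z/2)$, so the classes $2\mu_i$ span a primitive Lagrangian sublattice of this kernel.
\end{proof}

Consider the conditions
\begin{equation}\label{E:Theta}
\Theta\,W(v_e)=q\,\Theta,\qquad \Theta\,W(h(\mu_i))=x_i^{-2}\,\Theta
\end{equation}
on a covector $\Theta$ of $\VV_\T$. Their $r$-th powers hold by the gluing equations. They are compatible with the linear relations among the $v_e$ and $t$, because a flattening exists. By Lemma \ref{L:N} they define a line. Let $\Theta_\T$ be a unit Gaussian covector on this line. An isotopy of $\mu_i$ changes $h(\mu_i)$ by multiples of the $v_e-2t$, and so does not change $\Theta_\T$.

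\begin{definition}
The \emph{state sum} of $\T$ is $S(\T)=\Theta_\T(\psi^f)$, where $f$ is a flattening and $\psi^f$ is the tensor product of the corresponding vectors of the tetrahedra.
\end{definition}

It is defined up to a root of unity. By \eqref{E:flat} and Lemma \ref{L:N}, it does not depend on $f$.

\subsection{Example: Neumann--Zagier data}
Suppose that $\T$ has $n$ tetrahedra. Choose $n$ independent vectors among the $v_e-2t$ and the $h(\mu_i)$, and write them as the rows of $A\z+B\z''-\nu t$. Let $\mathsf w$ be the vector of their eigenvalues, which are $1$ or $x_i^{-2}$. Assume that $\det B=\pm1$, and put $Q=B^{-1}A$. Then \eqref{E:Theta} is a first order recursion in each variable, and solving it gives
\begin{multline}\label{E:DG}
S(\T)\doteq r^{-n/2}\big(z^{f''}(z'')^{-f}\big)^{\delta}\prod_{j=1}^nD(\theta_j^{-1})^{1/r}\\
\times\sum_{m\in(\Z/r)^n}\frac{\eta^{m\cdot Qm}\,s^{m\cdot B^{-1}\nu}\,\mathsf w^{B^{-T}m}\,\theta^{-Qm}}{\prod_j(q\theta_j^{-1};q)_{m_j}}.
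\end{multline}
Here $D(y)=\prod_{k=1}^{r-1}(1-q^{-k}y)^k$, and $f,f''$ are the vectors of values of the flattening on the $\z_j$ and the $\z_j''$. For $\ell=2r$ and $\mathsf w=1$, the right hand side is the quotient $\tau_{\gamma,r}/\tau_{\gamma,1}$ of the one-loop invariants of \cite[Definition 2.1]{DG}.

\section{Layerings and invariance}\label{S:layer}

We now read a stack of tetrahedra as an operator. This proves the invariance of $S$ and prepares the comparison with braidings.

\subsection{Flips}
Let $\Sigma$ be an ideally triangulated oriented surface, possibly with boundary. Its lattice is spanned by the edges, with $\omega=\sum_F\epsilon_F$ as seen from above. Let $V$ be an irreducible module of its quantum torus, and put $X_e=W(e)$ and $Y_e=sX_e$.

To flip an interior edge $e$ with $[e]\ne-1$, glue a tetrahedron on top of $e$, with $\z$ on both diagonals and $z=Y_e^{-r}$. Let $V'$ be the subspace of $V\otimes\VV$ on which $Y_e\otimes Z=q$. By (P1), it is a module for the flipped triangulation, in which the variable $Y$ of a surviving edge $a$ acts by $Y_a\otimes W(v_a)$, and that of the new edge by $1\otimes Z$.

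Projection onto $V'$ turns each $w\in\VV$ into a map $N(w):V\to V'$. We identify $V'$ with $V$ by matching the eigenvalues of $Y_e$ and $Z$. If $w$ is viewed as a function of $Z$, then $N(w)=w(qY_e^{-1})$. Up to scalars, a surviving edge $a$ now acts by $X_a$ times a power of $X_e$, and the new edge acts by $X_e^{-1}$.

A sequence of $m$ flips gives a complex $P$, its \emph{layering}, and by composition a linear map $w\mapsto N(w)$ on $\VV_P$. For an edge $e$ of $P$, the definition gives
\begin{equation}\label{E:N}
N(W(v_e)w)=
\begin{cases}
q\,N(w)&\text{if $e$ lies in neither the bottom nor the top},\\
q\,N(w)Y_e^{-1}&\text{if $e$ lies in the bottom only},\\
Y_e\,N(w)&\text{if $e$ lies in the top only},\\
Y_e\,N(w)Y_e^{-1}&\text{if $e$ lies in both}.
\end{cases}
\end{equation}

Put $\Phi_P=N(\psi^{\z}\otimes\cdots\otimes\psi^{\z})$. In all the sequences we use, each flipped edge has a neighbor with which it pairs to $\pm1$. Its $r$ eigenvalues then have equal multiplicities, so $\det\Phi_P\doteq1$. For a single flip, \eqref{E:psi} and \eqref{E:N} give
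\begin{equation}\label{E:mut}
X_a^{\pm1}\,\Phi=\Phi\,\big(W(\pm a)+W(\pm a\pm e)\big)\qquad\text{if }\omega(e,a)=\pm1,
\end{equation}
for an edge $a$ which occurs once as a side of the quadrilateral. So $\Phi_P$ implements the quantum coordinate change of Chekhov and Fock \cite{CF,BL}. These coordinate changes satisfy the pentagon relation, and flipping an edge twice gives the identity.

Suppose that the vertices of $\Sigma$ carry flags. Put one end of $e$ at $\infty$ and the other at $u$. Let $u_-$ and $u_+$ be the ends of the adjacent edges at $\infty$, where $u_-$ lies on the one which follows $e$ clockwise in its triangle. The \emph{shear coordinate} of $e$ is $(u_+-u)/(u-u_-)$. If each interior $[e]$ is the shear coordinate, then this remains true after a flip, and $z$ is the cross ratio of the flags.

Call a sequence of flips \emph{full} if it flips every interior edge of the initial triangulation. Let $\GG$ be the group of unitary monomials, modulo scalars, generated by these edges.

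\begin{lemma}\label{L:full}
For a full sequence, $N$ maps an orthonormal basis of $\VV_P$ to the elements of $\GG$, each repeated equally often and multiplied by a scalar of modulus $r^{-m/2}$.
\end{lemma}

\begin{proof}
In each tetrahedron take the basis of functions $r^{-1/2}(Z/\theta)^k$. The images are the products of powers of the flipped monomials. Each of these monomials lies in $\GG$. When an initial edge is flipped, it acts by its initial monomial times a product of monomials flipped earlier. So the flipped monomials generate $\GG$.
\end{proof}

\subsection{Invariance of the state sum}
The next statement is the analog of the invariance of the one-loop invariant at level one, see \cite{PW}. Its first case is the cyclic pentagon identity of \cite{FK}.

\begin{proposition}\label{P:moves}
The state sum is unchanged by $2$--$3$ and $0$--$2$ moves between nondegenerate triangulations.
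\end{proposition}

\begin{proof}
Let the move take $\T$ to $\T'$, and let $v_0$ be the vector of the new edge of valence three or two.

\emph{The $2$--$3$ move.} The two triangulations $P$ and $P'$ of the bipyramid are full layerings of a pentagon, with the same bottom and the same top. Choose an irreducible module for the bottom which produces the given shapes. The two sequences give the same coordinate change, and both determinants are roots of unity. So we can identify the top modules by a unitary Gaussian map in such a way that $\Phi_P=\Phi_{P'}$.

Here $\GG$ has order $r^2$. The maps $N_P$ and $N_{P'}$ have the same image, which is $\Phi_P$ times the span of $\GG$. By Lemma \ref{L:full}, the Gaussian map $\Pi=N_P^{-1}N_{P'}$ has an isometric adjoint. By \eqref{E:N}, we have $\Pi\,W(v_0)=q\Pi$, and $\Pi$ intertwines the operators $W(v_e)$ of the nine boundary edges. Peripheral curves can be chosen so that their contributions from $P$ and $P'$ are the same combinations of these nine vectors and $t$. Therefore $\Theta_{\T'}\doteq\Theta_\T\circ(1\otimes\Pi)$.

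A flattening $f'$ of $\T'$ differs on $P'$ from the taut form by $\omega(u',\cdot)$, where $u'$ is orthogonal to $v_0$. Modulo $v_0$ and $t$, the vector $u'$ is a combination of the nine boundary vectors. Let $u$ be the same combination in $P$. Then $[u]\doteq[u']$, and the taut form plus $\omega(u,\cdot)$ on $P$, together with $f'$ outside $P$, is a flattening $f$ of $\T$. Since $\Pi$ matches the taut vectors, \eqref{E:flat} gives $(1\otimes\Pi)\psi^{f'}\doteq\psi^f$.

\emph{The $0$--$2$ move.} The inserted pillow has $v_0=\z_1+\z_2$. Its four equatorial edges receive either $v_1=\z_1'+\z_2''$ or $2t-v_0-v_1$. One edge of $\T$ is split in two, and one of the halves, say $e$, satisfies $\omega(v_e,v_1)=1$.

By \eqref{E:psi}, the projection of $\psi^{\z_1}\otimes\psi^{\z_2}$ onto the eigenspace $W(v_0)=q$ is fixed by $W(v_1)$. The product of its $r$ coordinates is a root of unity. So it equals $\sqrt r\,\phi$, where $\phi$ is a unit Gaussian vector.

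The edge and peripheral vectors of $\T$ are obtained from those of $\T'$ by adding the two halves of the split edge, and subtracting contributions of the pillow which are combinations of $v_0$, $v_1$ and $2t$. Hence $\Theta_{\T'}(\,\cdot\otimes\phi)$ satisfies \eqref{E:Theta} for $\T$. Its norm is $r^{-1/2}$, because $\Theta_{\T'}$ is an eigencovector of $W(v_e)$, which permutes the $r$ eigenspaces of $W(v_1)$ cyclically.

Finally, add a multiple of $\omega(v_e,\cdot)$ to a flattening of $\T'$ so that it vanishes on $v_1$. It then restricts to a flattening of $\T$. On the pillow it differs from the taut form by a multiple of $\omega(v_1,\cdot)$, and $[v_1]=1$. Thus $S(\T')\doteq S(\T)$.
\end{proof}

Kalelkar, Schleimer and Segerman \cite{KSS} prove the following theorem. If the flags take infinitely many values, then nondegenerate ideal triangulations exist, and any two are connected through nondegenerate ones by $2$--$3$ and $0$--$2$ moves and their inverses.

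\begin{corollary}\label{C:inv}
If the flags take infinitely many values, then $S(\T)$ does not depend on the nondegenerate triangulation $\T$.
\end{corollary}

\section{Holonomy braidings versus flips}\label{S:braid}

The realization of $U$ and of its $R$-matrix on a punctured disc is known \cite{K2,HI,SS}, see also \cite{MR}. We state it in the conventions of Section \ref{S:hol}.

\subsection{Cyclic modules from bigons}
A \emph{bigon} is a horizontal once-punctured disc with two boundary vertices, the \emph{front} and \emph{back poles}. Let $a$ and $a'$ be its left and right sides. Let $b$ and $c$ join the puncture to the front and back poles. Then
$$\omega(b,a)=\omega(a,c)=\omega(a',b)=\omega(c,a')=1,\qquad \omega(a,a')=\omega(b,c)=0.$$
Impose $W(a+a')=y$ and $W(b+c)=y^{-2}$, where $y=(-1)^\ell x$. A direct computation shows that
\begin{gather*}
K=W(a+c+a'),\qquad \{1\}E=W(a')+W(a'+c),\\
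(-1)^\ell\{1\}F=W(a)+W(a+b)
\end{gather*}
defines an action of $U$ with $\Omega=x+x^{-1}$.

Write the line spanned by $(1,u)$ as $u\in\mathbb P^1(\C)$. The matrices $\varphi_+$ fix $\infty$ and the matrices $\varphi_-$ fix $0$. We take these as the flags of the front and back poles. Suppose that the flag of a strand, in the frame of the region to its left, is $u\ne0,\infty$. Let $V$ be the $r$-dimensional module of the bigon with
\begin{equation}\label{E:dict}
[a]=u,\qquad [b]=-\frac1{\kappa\lambda},\qquad [c]=-\frac\kappa\lambda,\qquad [a']=-\frac\lambda u.
\end{equation}
The eigenvector equation for $\varphi_+\varphi_-^{-1}$ reads $\varepsilon u=\kappa-\lambda$ and $\varphi=u(\kappa-\lambda^{-1})$. It says exactly that $V$ has the central character of the strand. So $V$ is the simple module of the strand.

Let $\Sigma_n$ be the union of $n$ bigons placed side by side, with edges $a_0,\dots,a_n$ joining the poles and edges $b_i,c_i$ at the $i$-th puncture. Its quantum torus acts irreducibly on $V_1\otimes\cdots\otimes V_n$, where a shared edge acts by $X_{a'}\otimes X_a$ on the two adjacent factors. By \eqref{E:dict}, the values $[b_i]$, $[c_i]$ and $[a_i]=-\lambda_iu_{i+1}/u_i$ of the interior edges are their shear coordinates. The value $[a_0]$ is the flag of the third vertex of the triangle containing $a_0$, and this too is preserved by flips. These values and the $y_i$ determine the module.

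\subsection{The braiding}
A positive half twist of $\Sigma_2$ keeps $b_1$ and $c_2$. It is realized by either of the following sequences.
\begin{enumerate}
\item[(I)] Flip $c_1$, which creates a loop at the front pole. Then flip $a_1$, then $b_2$, and then the loop.
\item[(II)] Flip $a_1$, which creates an edge between the punctures. Then flip $c_1$ and $b_2$, and then this edge.
\end{enumerate}
The two sequences differ by two pentagon relations. Negative half twists are realized by the inverse sequences. We call a layering \emph{nondegenerate} if each of its edges has two different flags.

\begin{proposition}\label{P:braid}
Let a colored link be the closure of $\beta$, and let $P$ be a nondegenerate layering which realizes $\beta$ by such sequences. Identify the top module with the bottom module by a unitary Gaussian isomorphism. Then $\Phi_P\doteq C_\beta$.
\end{proposition}

The proof is given in Appendix \ref{A:braid}.

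\section{Connected sums and the main theorem}\label{S:main}

\subsection{Inserting a braid}
Let $\T$ be a nondegenerate triangulation for a colored link $L$. A \emph{bigon of $\T$ around $L_1$} is a pair of faces forming a bigon, such that the link of the puncture is a meridian of $L_1$ and $a,a',b,c$ are four different edges of $\T$. The orientation of $L_1$ determines its upper side. The following lemma is proved in Appendix \ref{A:bigon}.

\begin{lemma}\label{L:bigon}
If $L_1$ is not central, then $0$--$2$ moves through nondegenerate triangulations turn $\T$ into a triangulation with a bigon around $L_1$.
\end{lemma}

Fix such a bigon, and choose the gauge in which its poles have flags $\infty$ and $0$. Let $L'$ be a second colored link. Suppose that it is the closure of an $n$-braid $\beta$, with $n\ge2$, whose first strand has the same meridian, flag and color as the puncture. Suppose also that $\beta$ has a full nondegenerate layering $P$ in this gauge.

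Glue the top of $P$ to its bottom along the last $n-1$ bigons. The result triangulates the exterior of $L'$ cut open, and its boundary consists of two bigons. Cut $\T$ along its bigon and insert this complex. We obtain a nondegenerate ideal triangulation $\T\#\beta$ of the exterior of $L\#L'$.

\begin{proposition}\label{P:insert}
We have $S(\T\#\beta)\doteq S(\T)\brk{L'}$.
\end{proposition}

\begin{proof}
We identify the top and bottom modules as in Proposition \ref{P:braid}. For an interior edge $e$ of $\Sigma_n$, let $\overline v_e$ and $\underline v_e$ be the vectors in $\Lambda_P$ of its top and bottom copies. They are orthogonal by (P1).

\emph{Step 1: the partial trace.} Let $\widehat K=1\otimes\kappa_2^{-1/r}K\otimes\cdots\otimes\kappa_n^{-1/r}K$, which is unitary. For $w\in\VV_P$ put
$$G(w)=\tr_{2,\dots,n}\big(\widehat K\,N(w)\big).$$
The group $\GG$ has order $r^{2n-1}$, and it is an orthogonal basis of the commutant of $K^{\otimes n}$. The operator $\Phi_P$ commutes with $K^{\otimes n}$. Hence so do the identification of the top with the bottom and every $N(w)$. Thus $G(w)$ commutes with $K$, and $G(w)=G_w(Y_b)$ for a function $G_w$ on the spectrum of $Y_b$.

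Fix a point $j$ of this spectrum. Then $G_w(j)=\tr(A\,N(w))$, where $A$ lies in the commutant and has squared Hilbert--Schmidt norm $r^{n-1}$. Summing over an orthonormal basis of $\VV_P$, Lemma \ref{L:full} gives
\begin{equation}\label{E:norm}
\sum_w|G_w(j)|^2=r^{1-2n}\cdot r^n\cdot r^{n-1}=1.
\end{equation}

\emph{Step 2: the action of the edges.} The operator $\widehat K$ commutes with all edges of $\Sigma_n$ other than $a_1$ and $a_n$, while
$$\widehat KY_{a_n}=qY_{a_n}\widehat K,\qquad \widehat KY_{a_1}=q^{-1}Y_{a_1}\widehat K.$$
By \eqref{E:N} and the cyclicity of the partial trace, replacing $w$ by $W(v)w$ changes $G=G(w)$ as follows.
\begin{itemize}
\item It becomes $qG$ if $v$ is the vector of an edge of $\T\#\beta$ all of whose corners lie in $P$. For the edge $a_n$, the factor $q$ comes from $\widehat K$.
\item It becomes $x^{-2}G$ for the meridian $v=\overline v_{b_i}+\overline v_{c_i}-2t$ of a strand with color $x$.
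\item It becomes $Y_eG$ for $v=\overline v_e$, and $qGY_e^{-1}$ for $v=\underline v_e$, where $e$ is $b_1$ or $c_1$.
\item It becomes $X_aGX_a^{-1}$ for $v=v_{a_0}$, and $X_{a'}GX_{a'}^{-1}$ for $v=\overline v_{a_1}+\underline v_{a_1}$.
\end{itemize}

\emph{Step 3: the covector.} In $\T$ write $v_b=v_b^-+v_b^+$ and $v_c=v_c^-+v_c^+$, according as the corners lie below or above the bigon. Put $Y=W(v_b^-)$. Its $r$-th power equals that of $Y_b$, since both are given by the shear coordinate of $b$. Define
$$\Theta(w_0\otimes w)=\Theta_\T\big(G_w(Y)\,w_0\big),\qquad w_0\in\VV_\T,\ w\in\VV_P.$$
This covector is Gaussian. It has norm one by \eqref{E:norm}, because the eigenspaces of $Y$ are orthogonal.

Apply (P1) to $\T$ cut along the bigon. The operators $W(v_a)$ and $W(v_{a'})$ have the same commutation relations with $Y$ as $X_a$ and $X_{a'}$ have with $Y_b$. The operators of all other edges of the cut complex commute with $Y$. Each pole of the bigon meets a cusp torus in an embedded arc, and these arcs are disjoint from each other and from the link of the puncture. We choose the peripheral curves of $\T$ away from the two arcs, and the meridians away from the bigon. By (P2), their operators commute with $Y$. Finally, $h(\mu_1)=v_b^-+v_c^--2t$, so
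$$\Theta_\T\,Y\,W(v_c^-)=qx_1^{-2}\,\Theta_\T,$$
which matches the relation $Y_bY_c=qx_1^{-2}$ on $V_1$.

The edges of $\T\#\beta$ with corners in both $\T$ and $P$ have vectors
$$v_b^-+\underline v_{b_1},\quad v_b^++\overline v_{b_1},\quad v_c^-+\underline v_{c_1},\quad v_c^++\overline v_{c_1},\quad v_a+v_{a_0},\quad v_{a'}+\overline v_{a_1}+\underline v_{a_1}.$$
Step 2 and the preceding paragraph show that each of them acts on $\Theta$ by $q$. They also give the required eigenvalues for the other edges and for the meridians. Therefore $\Theta\doteq\Theta_{\T\#\beta}$.

\emph{Step 4: the flattening.} Choose a flattening $f_0$ of $\T$ with $f_0(v_b^-)=1$. This is possible because we may add a multiple of $\omega(v_a,\cdot)$. Then $f_0$ has value $1$ on all four vectors $v_b^\pm,v_c^\pm$. Extend it by the taut form on $P$ to a form $f_1$.

In a layered cusp all sides are horizontal, so the taut form contributes nothing to a peripheral curve. Thus $f_1$ vanishes on meridians and longitudes chosen away from the poles. It has value $2$ on every edge, with two exceptions: its value is $0$ on $a_n$, and $4$ on the edge containing $a_1$. Put
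$$u=\sum_{i=2}^n\big(\overline v_{c_i}-\overline v_{b_i}\big).$$
By (P1), the form $\omega(u,\cdot)$ has value $2$ on $a_n$, value $-2$ on the edge containing $a_1$, and value $0$ on the other edges. By (P2) it vanishes on the peripheral curves, because they cross the top faces only at corners between $b_i$ and $c_i$. So $f=f_1+\omega(u,\cdot)$ is a flattening of $\T\#\beta$.

By \eqref{E:dict} we have $[u]=(\kappa_2\cdots\kappa_n)^2$, so $\psi^f\doteq(\kappa_2\cdots\kappa_n)^{-2\delta}\psi^{f_1}$. On the other hand $\kappa^{-1/r}K=\kappa^{2\delta}K^{1-r}$. Hence Proposition \ref{P:braid} and \eqref{E:F} give
$$G(\psi^{\z}\otimes\cdots\otimes\psi^{\z})\doteq(\kappa_2\cdots\kappa_n)^{2\delta}\brk{L'}\Id.$$
The two factors cancel, and $\Theta(\psi^f)\doteq S(\T)\brk{L'}$.
\end{proof}

\subsection{The state sum of the keychain}
The exterior of $\KK$ is the product of a four-punctured sphere with a circle. The meridians of the rings go around three of the punctures, and the meridian of the core is the circle factor.

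Triangulate the sphere by two bigons whose poles are the second and third rings, and whose punctures are the first ring and the core. For each of the six edges in turn, flip it and flip it back. Gluing the top to the bottom gives a triangulation $\T_\KK$ made of six pillows. It has a bigon around the first ring. For a fixed noncentral $g_1$, it is nondegenerate when $g_2$ and $g_3$ are generic.

\begin{lemma}\label{L:keyS}
We have $S(\T_\KK)\doteq r^{3/2}$.
\end{lemma}

\begin{proof}
The lattice of the sphere is the sum of a unimodular plane and the kernel of $\omega$. The kernel has a basis formed by the sum $v$ of all six edges and the sums of the edges at each of the three rings. So there is an $r$-dimensional module with the given shear coordinates on which the last three elements act by the $x_i^{-2}$.

Identify the top module with it, and put $\Theta_0(w)=\tr N(w)$. This Gaussian covector has norm one by Lemma \ref{L:full}. By \eqref{E:N}, it satisfies \eqref{E:Theta} for the edges and the rings. It is also an eigencovector for the sum $\overline v$ of the vectors of the six top edges. Each flip is undone by the next, so $\Phi\doteq\Id$. Thus $\Theta_0(\psi)\doteq r$, where $\psi$ is the vector of the taut form. Here this form is a flattening.

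Let $h$ be the vector of the meridian of the core. By (P2) we have $\omega(\overline v,h)=\pm1$, so the $r$ covectors $\Theta_0W(h)^k$ are orthonormal. The required eigenvalue of $W(h)$ is $1$. Hence
$$\Theta_{\T_\KK}\doteq r^{-1/2}\sum_{k\in\Z/r}\Theta_0W(h)^k.$$
The vector $h$ is a signed sum of equatorial vectors of the pillows. As we saw in the proof of Proposition \ref{P:moves}, these fix the projection of $\psi$ onto the eigenspaces of the edges of valence two. Therefore each term takes the value $\Theta_0(\psi)$ on $\psi$, and $S(\T_\KK)\doteq r^{-1/2}\cdot r\cdot r$.
\end{proof}

\subsection{The comparison theorem}
Let $L$ be a colored link with no central component. Form $L\#\KK$ along $L_1$ and the first ring, with $g_1=\rho(\mu_1)$. The matrices $g_2,g_3$, together with eigenlines of $g_2$, $g_3$ and $g_1g_2g_3$, are free parameters. They form an irreducible variety, and ``generic'' refers to this variety. The colors of the last two rings are arbitrary. For generic parameters the flags of $L\#\KK$ take infinitely many values, so its state sum $S(L\#\KK)$ is defined by Corollary \ref{C:inv}.

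\begin{proposition}\label{P:all}
For generic parameters, $S(L\#\KK)\doteq r^{3/2}\brk L$.
\end{proposition}

\begin{proof}
Write $L$ as the closure of a braid $\beta$ with at least two strands. Start the braid word with all the products $\sigma_i^2\sigma_i^{-2}$, and realize each crossing by sequence (I). The layering is then full.

We insert it into $\T_\KK$. The poles are the flags of the second and third rings, which are two independent generic points. Each edge of the layering joins a pole to a puncture, or joins the two poles, or is a loop around one puncture. The first two kinds are nondegenerate by genericity. So is the third, since no meridian of $L$ is central. Now apply Proposition \ref{P:insert} and Lemma \ref{L:keyS}.
\end{proof}

\begin{theorem}\label{T:main}
Let $L$ be a colored link such that no meridian has trace $\pm2$. For every nondegenerate ideal triangulation $\T$ of its exterior,
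$$F'(L)\doteq r^{3/2}\,S(\T).$$
\end{theorem}

\begin{proof}
By Lemma \ref{L:bigon} and Proposition \ref{P:moves}, we may assume that $\T$ has a bigon around $L_1$. Realize the braid $\sigma_1^2\sigma_2\sigma_3^2\sigma_2$ of $\KK$ by sequence (II) at each crossing. This layering is full.

Every crossing involves the core, whose meridian acts trivially on flags. So the edges from the poles to the first ring, and the edges between the poles which have neither of the other rings on their left, have the same flags as $a,a',b,c$. They are nondegenerate. Every other edge involves $g_2$, $g_3$, one of their fixed points, or the flag of the core. The last is a fixed point of a conjugate of $g_1g_2g_3$. These edges are nondegenerate for generic parameters.

We can therefore insert the keychain into $\T$. Proposition \ref{P:insert} and \eqref{E:keyF} give
$$S(L\#\KK)\doteq S(\T)\,\frac{r^3}{\qd(x_1)}.$$
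Choose the parameters so that Proposition \ref{P:all} also applies. Comparing the two values gives $\qd(x_1)\brk L\doteq r^{3/2}S(\T)$.
\end{proof}

If $\rho$ has Zariski dense image, then every orbit in $\mathbb P^1(\C)$ is infinite, so $\T$ exists for every choice of flags. Since $F'$ does not involve the flags, $S$ is unchanged when a flag is replaced by the other eigenline and $x_i$ by $x_i^{-1}$. Since $S$ does not involve a framing, $F'$ is independent of the framing up to a root of unity.

\begin{remark}\label{R:par}
The state sum is defined for parabolic meridians too, and locally it is represented by a holomorphic function of the shapes and colors. So $F'$ extends continuously to the complete structure of a hyperbolic link, with $x_i^2=1$. For a knot with $\ell=2r$ and $\det B=\pm1$, its value there is $r^{3/2}\tau_{\gamma,r}/\tau_{\gamma,1}$, by \eqref{E:DG}.

As a check, take the figure-eight knot and $r=2$. Formula \eqref{E:DG} gives $|S|=\sqrt3$, so $|F'|^2=24$. This is four times the modulus of the Reidemeister torsion for the lift with meridian trace $-2$. The factor four is the same as for the unknot, in agreement with \cite{MS1}.
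\end{remark}

\subsection{Abelian connections}
Proposition \ref{P:all} does not require a nondegenerate triangulation for $L$ itself.

\begin{corollary}\label{C:abelian}
Let $\ell=2r$. For every knot $L$ there is an ideal triangulation $\T'$ of the exterior of $L\#\KK$, independent of $r$, with the following properties.
\begin{enumerate}
\item For every $x$ with $x^{2r}\ne1$, the ADO invariant of $L$ with color $x$, normalized to be $1$ on the unknot, is $r^{-3/2}S(\T')$ at a nondegenerate solution of the gluing equations.
\item The $r$-th Kashaev invariant of $L$ is $r^{-3/2}S(\T')$ at a nondegenerate solution which is independent of $r$.
\end{enumerate}
Both equalities hold up to a root of unity.
\end{corollary}

\begin{proof}
Take the triangulation in the proof of Proposition \ref{P:all}. For an abelian $\rho$ in the diagonal gauge, the holonomy braiding is proportional to the ADO braiding \cite[Section 4.5 and Appendix F]{BGPR}. For the weight $\alpha$, the determinant normalization divides the latter by $\xi^{\alpha^2/2}$, which is the framing factor up to a root of unity. So $\brk L$ is the ADO invariant with framing zero, and (1) follows from Proposition \ref{P:all}.

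For (2), let
$$\rho(\mu)=-\begin{pmatrix}e^{a}&1\\0&e^{-a}\end{pmatrix},\qquad x=e^{a/r},$$
with the first coordinate axis as flag, and let $a\to0$. The meridian stays noncentral, so $\T'$ stays nondegenerate for generic $g_2,g_3$. The ADO invariant tends to the Kashaev invariant \cite{MM}, and we conclude by Remark \ref{R:par}.
\end{proof}

\section{Growth and volume}\label{S:volume}

Theorem \ref{T:main} lets us compute $F'$ on a geometric triangulation, where its growth can be visible. In this section $\ell=2r$, so that $q=e^{2\pi i/r}$.

Let $L$ be a hyperbolic link whose exterior is a face-to-face union of regular ideal tetrahedra or octahedra. Let $\T$ be obtained by splitting each octahedron into four tetrahedra along a diagonal. Examples are the figure-eight knot, the Whitehead link and the Borromean rings. Every link is a sublink of an octahedral one \cite{V}.

\begin{theorem}\label{T:volume}
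Fix $\rho$ with no meridian of trace $\pm2$, and flags for which $\T$ is nondegenerate. Fix logarithms $a_i$ of the $-\lambda_i$, and for each $r$ put $x_i=e^{a_i/r}$. Then
$$\lim_{r\to\infty}\frac{2\pi}r\log|F'(L)|=\Vol(S^3\setminus L).$$
The same holds for $r^{3/2}S(\T)$ when the meridians are parabolic.
\end{theorem}

\begin{proof}
By Theorem \ref{T:main} it is enough to treat $S(\T)$. In each octahedron put $\z$ on the diagonal. Choose $\theta$ and $\theta''$ by means of fixed logarithms, so that they are $1+O(1/r)$. The flattening contributes a factor which is bounded above and below. So we must estimate $\Theta_\T(\phi)$, where $\phi$ is the projection of $\bigotimes\psi^{\z}$ onto the eigenspaces of the diagonals. This projection imposes $m_1+\dots+m_4\equiv\text{const}\pmod r$ in each octahedron, with a constant independent of $r$.

\emph{The size of $\phi$.} Let $\Lob$ be the Lobachevsky function. Uniformly for $0\le m<r$, we have
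$$|\psi^{\z}(m)|=r^{O(1)}\exp\Big(\frac r\pi\Lob\Big(\frac{\pi m}r\Big)\Big).$$
On compact subsets of $0<m/r<1$, the Euler--Maclaurin formula gives a full asymptotic expansion of $\log\psi^{\z}(m)$ with smooth coefficients, up to an additive constant.

The function $\Lob$ has a unique maximum modulo $\pi$, at $\pi/6$. A sum of four values of $\Lob$, with arguments adding up to $0$ modulo $\pi$, has a unique maximum, where all arguments are $\pi/4$. Both maxima are nondegenerate. Their values are half the volumes of the regular ideal tetrahedron and octahedron. Hence
$$\|\phi\|=r^{O(1)}\exp\Big(\frac r{2\pi}\Vol(S^3\setminus L)\Big).$$
Moreover, on the scale $\sqrt r$ around the maximum, $\phi$ is a constant times a linear phase times a function which converges with all derivatives to a centered Gaussian. It has Gaussian decay away from the maximum. At the maximum, $Z$ tends to $e^{-\pi i/3}$ or $-i$, and $Z''$ acts to leading order by $1-Z^{-1}$. These are the complex conjugates of the geometric shapes. They satisfy the gluing and completeness equations.

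\emph{Signs.} Since $\eta\to-1$, we must check that the ordering in $W(v)$ introduces no sign in these equations. Define a quadratic refinement of $\omega$ modulo $2$ by
$$\sigma(k\z+k'\z'+k''\z'')=kk'+k'k''+k''k,$$
summed over the tetrahedra. Then $(-1)^{\sigma(v)}W(v)$ is the Weyl ordered monomial for the parameter $\xi$, which tends to $1$.

The number $\sigma(v_e)$ counts pairs of corners of $e$ on a common face of a tetrahedron. Each pair has a partner across that face, so $\sigma(v_e)=0$. For the meridian $v_b^-+v_c^--2t$ of a bigon, exactly two pairs have no partner, so again $\sigma=0$. A $0$--$2$ move changes $h(\mu_i)$ by equatorial vectors of the pillow, which does not change $\sigma$. The proof of Lemma \ref{L:bigon} uses only that the meridian is not $\pm\Id$. Hence $\sigma$ vanishes on the isotropic lattice $\LL$ spanned by the $v_e-2t$ and the $h(\mu_i)$.

\emph{The overlap.} For $v\in\LL$, let $U(v)$ be $W(v)$ divided by its eigenvalue on $\Theta_\T$. This eigenvalue is $\exp O(|v|/r)$, and $U(v)$ is unitary. Let $\LL'$ be the quotient of $\LL$ by the vectors of the diagonals, which fix $\phi$, and let $d$ be its rank. Then
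$$|\Theta_\T(\phi)|^2=r^{-d}\sum_{v\in\LL'/r\LL'}\langle\phi,U(v)\phi\rangle.$$
Choose each representative $v$ of minimal length. The lattice $\LL$ is primitive, so $|v|$ is comparable to the size modulo $r$ of the shift and modulation by which $U(v)$ acts on the support of $\phi$. Gaussian decay and summation by parts therefore give
$$|\langle\phi,U(v)\phi\rangle|\le C_k\,(1+|v|^2/r)^{-k}\,\|\phi\|^2\qquad\text{for every }k.$$
Suppose that $v/\sqrt r\to v'$. The value of $U(v)$ at the maximum is $1+o(1)$, by the gluing and completeness equations and the vanishing of $\sigma$. So $\langle\phi,U(v)\phi\rangle/\|\phi\|^2$ tends to the expectation of a Weyl translation in a centered Gaussian state. This is $e^{-\mathsf Q(v')}$ for a positive definite quadratic form $\mathsf Q$.

By dominated convergence, $|\Theta_\T(\phi)|^2\sim C\,r^{-d/2}\|\phi\|^2$ with $C=\int e^{-\mathsf Q}>0$. The theorem follows.
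\end{proof}

\appendix

\section{Proof of Lemma \ref{L:sym}}\label{A:sym}

As $z\to0$ or $z\to\infty$, the ratios $\psi(m)/\psi(m-1)$ tend to roots of unity. So $\psi^{\z}$ tends to a Gaussian vector of norm $\sqrt r$. For $z\to\infty$ the limit is an eigenvector of $Z''$.

As $z\to1$, take $\theta\to1$. Then $\theta''\to0$, and the coordinate $\psi(0)$ dominates. The normalization reads
$$\psi(0)^r(z'')^{(r-1)/2}\doteq\prod_{m=0}^{r-1}(q\theta^{-1};q)_m.$$
The right hand side tends to $r^{r/2}$ up to a root of unity, because $(q;q)_m(q^{-1};q^{-1})_{r-1-m}=r$. So $(z'')^\delta\psi^{\z}$ tends to a Gaussian eigenvector of $Z$ of norm $\sqrt r$.

The same statements hold after a cyclic permutation. Write $\psi^{\z''}=C(z)(z')^{-\delta}\psi^{\z}$. The algebraic function $C$ has no zero or pole outside $\{0,1,\infty\}$. Its branches differ by roots of unity, so a power of $C$ is rational. By the limits above, $C$ is bounded and bounded away from zero at $0$, $1$ and $\infty$. Hence it is constant. As $z\to\infty$, both $\psi^{\z}$ and $(z')^\delta\psi^{\z''}$ tend to Gaussian vectors of norm $\sqrt r$. So $C$ is a root of unity.\qed

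\section{Proof of Proposition \ref{P:braid}}\label{A:braid}

We first show that the coordinate change of a positive half twist of $\Sigma_2$ restricts to $\tau\circ\RR$ on $U\otimes U$. For this we treat $\xi$ as an indeterminate and work in skew fields of fractions. The half twist exchanges the central monomials $W(b_i+c_i)$ and preserves $W(a_0+a_1+a_2)=y_1y_2$. So it is compatible with exchanging $y_1$ and $y_2$.

Let $e_0,\dots,e_k$ be the edges at the front pole, from left to right. Then
$$(-1)^\ell\{1\}\Delta F=\sum_{j<k}W(e_0+\dots+e_j),\qquad \Delta K^{-1}=W(e_0+\dots+e_k).$$
By \eqref{E:mut}, these expressions are preserved by each flip of sequence (II). Indeed, removing an edge from the pole merges two consecutive terms of the sum, and adding one does the reverse. The same argument at the back pole applies to $\Delta E$. So the half twist fixes $\Delta(U)$.

Next we follow $E\otimes1$ through sequence (I). Denote the three edges created first by $o$ (the loop), $b'$ and $a_1'$. After the first flip, \eqref{E:mut} gives
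$$\{1\}E\otimes1=y_1\big(W(-a_0)+W(-a_0+c_1)\big)=y_1W(-a_0-o).$$
This monomial commutes with the next two flipped edges. It becomes $y_1W(-a_0-b'-o)$ and then $y_1W(-a_0-b'-a_1'-o)$. The last flip is the inverse of a flip of the first kind, made in the second bigon. It turns this monomial into $K\otimes\{1\}E$. So $E\otimes1$ is sent to $K\otimes E$. Rotating $\Sigma_2$ by a half turn preserves the half twist, and shows that $1\otimes F$ is sent to $F\otimes K^{-1}$.

By \eqref{E:R}, the half twist and $\tau\circ\RR$ agree on $\Delta(U)$, $E\otimes1$ and $1\otimes F$. Put $A=[\Delta F,E\otimes1]$. Then
$$(E\otimes1)A-qA(E\otimes1)=\frac{q^2-1}{\{1\}}\,EK\otimes1.$$
So the two maps agree on $K\otimes1$, and hence on $1\otimes K$, $1\otimes E$ and $F\otimes1$.

The denominators of the two maps do not vanish identically at our root of unity. So they agree there on modules with generic central character. By continuity they agree whenever the flips are nondegenerate. Indeed, $\RR$ is regular at such a point, since its only denominator is a ratio of two values of $K^r$, see \cite[Section 6.2]{BGPR}.

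For a closed colored braid, the top and bottom modules have the same parameters, and so they are isomorphic. We have shown that $\Phi_P$ and $C_\beta$ induce the same conjugation. They are proportional by Schur's lemma, and both determinants are roots of unity.\qed

\section{Proof of Lemma \ref{L:bigon}}\label{A:bigon}

We work in the spine dual to $\T$. Its faces and edges are dual to the edges and faces of $\T$, and each complementary region of its lift has a flag. A $0$--$2$ move is made near an arc properly embedded in a face, see \cite{KSS}. It cuts the face in two, and brings into contact the third regions at the two ends of the arc. It preserves nondegeneracy exactly when these regions have different flags. Each of the other faces along the two end edges acquires a short new edge.

Project a meridian of $L_1$ to a curve $\alpha$ in general position in the spine. The edges of the spine cut $\alpha$ into $k$ arcs. Lift $\alpha$ to the boundary of a region with flag $p$. The regions on the other side of the successive arcs have flags $p_j$, $j\in\Z$. They satisfy $p_j\ne p_{j+1}$ and $p_{j+k}=gp_j$, where $g=\rho(\mu_1)$.

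\emph{Step 1: an embedded curve.} At a vertex of the region with flag $p$, the other three regions have different flags. Call one of them $p'$, and choose among the other two a flag $p''\ne gp'$. Isotope $\alpha$ so that it winds near this vertex. We can arrange that it has marked arcs with flags $p'$ and $p''$, and that the segments from $p'$ to $p''$ and from $p''$ to $gp'$ each contain three different flags.

A double point of $\alpha$ comes from two arcs on opposite sides of one face. Push an edge of this face across the double point. This is an isotopy, which separates the two arcs by a finger of a third region. It inserts new arcs but no new double points. So we may assume that $\alpha$ is embedded in the spine.

\emph{Step 2: two arcs.} Consider a polygon whose vertices have at least three colors, with adjacent vertices colored differently. It has a triangulation in which every diagonal joins different colors. Indeed, some vertex has neighbors of different colors. If its own color occurs nowhere else, join it to all other vertices. Otherwise cut it off and use induction.

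Apply this to the two segments of Step 1. Cutting off an ear of the triangulated polygon is a nondegenerate $0$--$2$ move along the corresponding arc of $\alpha$. After the move, $\alpha$ passes directly between the two neighboring faces and is still embedded. At the end, $\alpha$ consists of the two marked arcs. They lie in faces $b$ and $c$, with flags $p'$ and $p''$ respectively. The third faces along the two edges crossed by $\alpha$ are $a$ and $a'$.

\emph{Step 3: four different faces.} Since $g\ne\pm\Id$, it fixes at most one point other than $p$. By symmetry we may assume $gp'\ne p'$. Then the moves along two arcs in $c$, parallel to $\alpha$ and on either side of it, are nondegenerate. They replace $c$ by a face contained in a small neighborhood of $\alpha$.

These moves also put short edges on the sheets $b$, $a$ and $a'$, on both sides of each point where $\alpha$ crosses an edge. The third regions along consecutive edges of a face have different flags. So, in each of these sheets, we can choose cutting arcs near $\alpha$ with different flags at their two ends. The moves along them replace $b$, $a$ and $a'$ by faces contained in the neighborhood of $\alpha$. The four faces are now different discs. The two edges crossed by $\alpha$ are dual to the required bigon.\qed

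\end{document}
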